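# Convergence to travelling waves and terraces in the diffusive Kermack–McKendrick model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the spatial SIR model in which susceptibles diffuse as well as infectives. This system has no comparison principle and no reduction to a scalar equation. We assume that the diffusivity of the susceptibles is less than twice that of the infectives. For one strain, in any dimension, we prove that every compactly supported outbreak above the epidemic threshold converges to the minimal travelling wave, with the exact logarithmic shift. For any number of strains on the line and almost all parameters, we prove convergence to a terrace of travelling waves. A finite recursion gives the strains that spread, their speeds and their final sizes. This answers, for generic parameters, a question of Ducasse and Nordmann. The main tool is a relative entropy taken with respect to the wave itself.

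## 1. Introduction

We consider, for $t>0$ and $x\in\mathbb R^n$,

$$
\partial_tS=D\Delta S-S\sum_{k=1}^N\alpha_kI_k,\qquad
\partial_tI_k=d_k\Delta I_k+(\alpha_kS-\mu_k)I_k. \tag{1.1}
$$

Here $D\ge0$ and $d_k,\alpha_k,\mu_k>0$. Initially $S$ is a constant $S_0>0$, and each $I_k$ is continuous, nonnegative, nonzero and compactly supported. We assume $\alpha_kS_0>\mu_k$ for some $k$, and write $R_k=\mu_k\int_0^tI_k$ for the removed individuals.

### 1.1 Previous results

**One strain, $D=0$.** Here $R$ solves a scalar KPP equation. Källén [16] constructed the waves, and Ducrot and Giletti [9] used the scalar reduction to prove convergence to them. The logarithmic shift is that of the scalar theory [5, 10, 13, 21, 22].

**One strain, $D>0$.** This model goes back at least to Noble's study of the plague [20], and the reduction fails for it. Hosono and Ilyas [15] constructed the waves. Spreading speeds were obtained in [3] for exponentially decaying data and by Ducrot [8] for fast decaying data. To my knowledge, neither convergence to a wave nor the value of $S$ behind the front was known for general compactly supported data, even when $D=d$.

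For general systems without a comparison principle, Avery and Scheel [1, 2] prove front selection under spectral hypotheses, for certain open classes of steep data. Global logarithmic asymptotics are known for some other non-monotone models [4, 6, 23].

**Several strains.** Ducasse and Nordmann [7] treated $D=0$, $n=1$. They found the speeds and final sizes when the speeds are well separated, and left the general case open. Without separation, a front can be accelerated by the medium ahead of the preceding front. This *nonlocal pulling* is known for scalar equations in shifting media and for systems of two or three species [11, 14, 18]; see the survey [17].

### 1.2 Results

Fix one strain $(d,\alpha,\mu)$ and a level $\sigma$ with $r=\alpha\sigma-\mu>0$. By [16] for $D=0$ and [15] for $D>0$, for every $c\ge2\sqrt{dr}$ there is a positive solution of

$$
DU''+cU'=\alpha UV,\qquad dV''+cV'+(\alpha U-\mu)V=0 \tag{1.2}
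$$

with $(U,V)(+\infty)=(\sigma,0)$ and $(U,V)(-\infty)=(\sigma_-,0)$ for some $\sigma_-<\sigma$. When $D<2d$, this wave is unique up to translation (Corollary 3.2), and we write $\sigma_-=F(\sigma,c)$.

**Theorem A.** *Let $N=1$, $n\ge1$ and $0\le D<2d$. Put $\lambda=\sqrt{(\alpha S_0-\mu)/d}$ and $c=2d\lambda$, and let $(U,V)$ be the wave of speed $c$ with $\sigma=S_0$. There are $C,\gamma>0$ and a continuous function $\xi$ on the unit sphere such that, with*

$$
z=|x|-ct+\frac{n+2}{2\lambda}\log t-\xi(x/|x|),
$$

*we have, for $t\ge1$ and $x\neq0$,*

$$
|S(t,x)-U(z)|+|I(t,x)-V(z)|\le C(1+|x|+Dt)^{-\gamma}.
$$

For $D>0$ the convergence is therefore uniform in $\mathbb R^n$, and $S(t,x)\to F(S_0,c)$ at every point, whatever the initial outbreak.

For several strains we use the following **recursion**. Start from $S_0$ and $p_{k,0}=+\infty$. At stage $j$, put $r_{k,j}=\alpha_kS_j-\mu_k$, and call strain $k$ *active* if $r_{k,j}\ge0$. If no strain is active, stop and set $m=j$. Otherwise put

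$$
v_{k,j}=\inf_{0<p\le p_{k,j}}\Big(d_kp+\frac{r_{k,j}}p\Big),\qquad c_{j+1}=\max_{k\text{ active}}v_{k,j}.
$$

The parameters are *nondegenerate* if, at every stage, this maximum is positive and is attained by a single strain $k_{j+1}$. Then set $S_{j+1}=F_{k_{j+1}}(S_j,c_{j+1})$ and, for the strains that remain active,

$$
p_{k,j+1}=\frac{c_{j+1}}{2d_k}-\sqrt{\Big(\frac{c_{j+1}}{2d_k}-p_{k,j}\Big)_+^2+\frac{\alpha_k(S_j-S_{j+1})}{d_k}}. \tag{1.3}
$$

Section 2.3 shows that the recursion is well defined, that $c_1>\dots>c_m$, and that nondegeneracy holds for almost every $(\mu_1,\dots,\mu_N)$. Let $(U_j,V_j)$ be the wave of strain $k_j$ with speed $c_j$ that lowers $S$ from $S_{j-1}$ to $S_j$.

**Theorem B.** *Let $n=1$ and $0\le D<2\min_kd_k$, and let the parameters be nondegenerate. There are $C,\gamma>0$ and Lipschitz functions $X_j^\pm$ with $\dot X_j^\pm=c_j+O(t^{-\gamma})$ such that, for $t\ge1$, $\pm x\ge0$ and $z_j=|x|-X_j^\pm(t)$,*

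$$
\Big|S-S_m-\sum_{j=1}^m\big(U_j(z_j)-S_j\big)\Big|+\sum_{j=1}^m|I_{k_j}-V_j(z_j)|+\sum_{k\ne k_1,\dots,k_m}I_k\le C(1+|x|+Dt)^{-\gamma}. \tag{1.4}
$$

*As $|x|\to\infty$, $R_k(\infty,x)$ tends to $S_{j-1}-S_j$ if $k=k_j$, and to $0$ for all other strains.*

Theorem B is new even for $D=0$. In that case the recursion is explicit, because $F(\sigma,c)$ is the smaller root $s$ of the classical final-size equation $s-\frac\mu\alpha\log s=\sigma-\frac\mu\alpha\log\sigma$. For $D>0$, identity (2.6) shows that $F$ is strictly larger than this root. So mobility of the susceptibles strictly reduces the final size of a one-strain epidemic.

**Nonlocal pulling changes which strains survive.** Take $D=0$, $S_0=1$ and all $d_k=1$. Let

$$
\alpha_1-\mu_1=1,\quad \mu_1/\alpha_1=1/(2\log2),\quad(\alpha_2,\mu_2)=(1.62,\,0.72),\quad(\alpha_3,\mu_3)=(0.5,\,0.09).
$$

Then $c_1=2$ and $S_1=1/2$. At this level strains 2 and 3 have KPP speeds $0.6$ and $0.8$. The rule of [7], used outside its hypotheses, would select strain 3 and eliminate strain 2. In fact $p_{2,1}=0.1$, $v_{2,1}=1$ and $v_{3,1}=0.8$. Strain 2 comes second and leaves $S_2\in(0.39,0.40)$, and strain 3 comes third.

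**Limitations.** I do not treat $D\ge2d$, or degenerate parameters. Some condition on ties is necessary: two identical strains with proportional data stay in that proportion forever.

### 1.3 Method

We use Volterra's function $H(u|v)=u-v-v\log(u/v)$. It is classical relative to constant states [12, 23]. We take it relative to the wave and test it against an adjoint weight, as in the general relative entropy method for linear equations [19]. The coupling terms cancel if both equations receive the same weight, and a suitable common weight exists when $D<2d$. This shows that *a solution with the leading edge of a wave is close to that wave* (Section 3).

The leading edge of the first front is computed from a Dirichlet heat equation, following the idea of [13, 21] (Section 4). Later fronts move through a medium that is only approximately known. For them we prove that a rough estimate of $\log I$ already forces the wave profile (Section 5). Section 6 is an induction over the fronts.

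## 2. Preliminaries

The letter $C$ denotes large constants and $a$ small positive constants. The exponents $\gamma,\theta>0$ may be decreased finitely many times. A quantity is *negligible* if it is smaller than every negative power of the current large parameter. When $D=0$, comparison for $S$ means integration along characteristics. We write $\langle x\rangle=(1+|x|^2)^{1/2}$.

### 2.1 Linear estimates

**Lemma 2.1.** *For $t>0$ we have $0<S\le S_0$ and $0<I_k\le M$ for some constant $M$. If $D=0$, then $\int_0^\infty\int_{|x|\le x_0}I_k<\infty$ for every $x_0$.*

*Proof.* Positivity and the bound on $S$ follow from the maximum principle. Let $\phi=e^{-a\langle x-x_1\rangle}$, so that $|\Delta\phi|\le Ca\phi$. For small $a$,

$$
\frac d{dt}\int\phi\Big(S+\sum I_k\Big)\le CD-\frac{\min\mu_k}2\int\phi\sum I_k .
$$

This gives the last claim, and bounds $\int\phi I_k$ uniformly in $t$ and $x_1$. Finally, $I_k(t+1)\le Ce^{d_k\Delta}I_k(t)$. ∎

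Comparison with the linearised equation gives

$$
I_k\le C\exp\big(r_{k,0}t-(|x|-C)_+^2/4d_kt\big). \tag{2.1}
$$

Let $u>0$ solve $u_t=d\Delta u+qu$ for $t>t_0-1$, with $q$ bounded. Iterating the parabolic Harnack inequality gives, for bounded velocities $v$,

$$
u(t_0+\tau,x_0+v\tau)\ge e^{-C\tau}u(t_0,x_0)\qquad(\tau\ge1). \tag{2.2}
$$

Suppose also that $n=1$ and that $q\ge q_0$ within distance $\tau^{1/3}$ of the segment joining these two points. Then we have the *tube estimate*

$$
\log u(t_0+\tau,x_0+v\tau)\ge\log u(t_0,x_0)+\Big(q_0-\frac{v^2}{4d}\Big)\tau-C\tau^{1/3}. \tag{2.3}
$$

To see this, use (2.2) during a time $\tau^{1/3}$. Then compare with the Dirichlet mode $e^{-v\zeta/2d}\cos(\pi\zeta/2\tau^{1/3})$, where $\zeta=x-x_0-v(t-t_0)$.

The Dirichlet kernel of $\partial_t-d\partial_z^2$ on $z>0$ is

$$
G(\tau,z,z')=zP(\tau,z')\,e^{-z^2/4d\tau}\,\frac{\sinh(zz'/2d\tau)}{zz'/2d\tau},\qquad P(\tau,z)=\frac{z\,e^{-z^2/4d\tau}}{\sqrt{4\pi}\,(d\tau)^{3/2}}. \tag{2.4}
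$$

It satisfies $G\le Czz'\tau^{-3/2}$ and $d\int_0^\infty G\,d\tau=\min(z,z')$.

### 2.2 The waves

Write $c=d\lambda+r/\lambda$ with $0<\lambda\le\sqrt{r/d}$, and put

$$
b=c-2d\lambda\ge0,\qquad \nu=\lambda(c-D\lambda),\qquad W=e^{\lambda z}V .
$$

The minimal speed corresponds to $b=0$. The hypothesis $D<2d$ is used only through its consequence $\nu>0$.

**Lemma 2.2.** *We have $U'>0$ and $0<\sigma_-<\mu/\alpha$. The limits at $-\infty$ are reached exponentially fast, and $\sigma-U\le Ce^{-3\lambda z/4}$. After a translation, which we fix from now on,*

$$
W=z_++O(1)\ \text{ if }b=0,\qquad W=1+O(e^{-az_+})\ \text{ if }b>0. \tag{2.5}
$$

*Moreover,*

$$
\mu\int V=c(\sigma-\sigma_-),\qquad \log\frac\sigma{\sigma_-}=\frac\alpha\mu(\sigma-\sigma_-)-\frac Dc\int\Big(\frac{U'}U\Big)^2. \tag{2.6}
$$

*Proof.* If $D>0$, then $e^{cz/D}U'$ increases from $0$, so $U'>0$. For $D=0$ this is immediate.

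If $\sigma_-\ge\mu/\alpha$, then $dV'+cV$ would be strictly decreasing with both limits zero. Hence $\sigma_-<\mu/\alpha$, and $V$ decays exponentially at $-\infty$. Integrating the first equation gives $c(U-\sigma_-)\le\alpha U\int_{-\infty}^zV$. So $\sigma_->0$, and $U$ converges exponentially.

Next, $dW''+bW'=\alpha(\sigma-U)W>0$, so $W'>0$. The function $g=W'/W>0$ solves $dg'=\alpha(\sigma-U)-bg-dg^2$, and therefore tends to $0$ at $+\infty$. Thus $V=e^{-\lambda z+o(z)}$. Since $D\lambda<c$, the identity

$$
D(\sigma-U)'+c(\sigma-U)=\alpha\int_z^\infty UV
$$

gives the bound on $\sigma-U$. Hence $dW'+bW$ increases exponentially fast to a positive limit, which gives (2.5).

For (2.6), integrate the sum of the equations (1.2), and then the first equation divided by $U$. ∎

### 2.3 The recursion

For a strain $k$ active at stage $j$, with $p_{k,j}>0$, define

$$
\omega_{k,j}(s)=\max_{0\le p\le p_{k,j}}\big(ps-d_kp^2-r_{k,j}\big),\qquad s\ge0 .
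$$

Then $\omega_{k,j}'(s)=\min(p_{k,j},s/2d_k)$. So $\omega_{k,j}$ is increasing and $C^{1,1}$, and its only zero is $v_{k,j}$.

By Lemma 2.2, $k_{j+1}$ is inactive from stage $j+1$ on, so $m\le N$. If $k$ is active at stage $j+1$, then $k\neq k_{j+1}$, and so $\omega_{k,j}(c_{j+1})>0$. Formula (1.3) says that $p_{k,j+1}$ is the smaller root of

$$
pc_{j+1}-d_kp^2-r_{k,j+1}=\omega_{k,j}(c_{j+1}).
$$

Consequently

$$
0<p_{k,j+1}<\frac{c_{j+1}}{2d_k},\qquad\omega_{k,j+1}(c_{j+1})=\omega_{k,j}(c_{j+1})>0. \tag{2.7}
$$

In particular $v_{k,j+1}<c_{j+1}$, so the speeds decrease.

Suppose the recursion first degenerates at stage $j$, and let strain $l$ attain the maximum there. The earlier stages are those of the system without $l$. Hence $S_j$, $p_{l,j}$ and the $v_{k,j}$ with $k\neq l$ are determined by the parameters other than $\mu_l$. Since $v_{l,j}$ is strictly decreasing in $\mu_l$, degeneracy determines $\mu_l$ as well. The degenerate parameters thus lie on finitely many graphs. These graphs are Borel, since $F$ is Borel (its graph is the projection of a Borel set of profiles). They therefore have measure zero.

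## 3. The leading edge determines the front

Fix a strain and a wave as in Section 2.2. We use moving coordinates $(z,y)\in\mathbb R\times\mathbb R^{n-1}$, and consider solutions of

$$
S_t=D\Delta S+cS_z-(\alpha I+f)S,\qquad I_t=d\Delta I+cI_z+(\alpha S-\mu)I \tag{3.1}
$$

with $0<S,I\le M$ and $0\le f\le M$. The term $f$ represents the other strains. The function $w=e^{\lambda z}I$ solves

$$
w_t=d\Delta w+bw_z+\alpha(S-\sigma)w. \tag{3.2}
$$

Moving the origin to $z=Y$ preserves (3.1) and multiplies $w$ by $e^{-\lambda Y}$.

**Proposition 3.1.** *Fix $q\ge2$. Let $L$ be large and $h=(\log L)^q$. Let $(S,I)$ solve (3.1) for $-3L^2\le t\le0$. Suppose that in $Q=[-2L^2,0]\times\{|z|,|y|\le L^3\}$:*

- **(M1)** *$f\le L^{-6}$, and $|S-\sigma|\le L^{-4}$ for $z\ge h$.*
- **(M2)** *$|w-W|\le h$. If $b>0$, then also $|w-W|\le L^{-2}$ for $z\ge h$.*

*Then $|S-U|+|I-V|\le L^{-\theta}$ for $-2\le t\le0$, $y=0$ and $-\frac{\log L}{2\lambda}\le z\le L^3$. The exponent $\theta>0$ and the threshold for $L$ depend only on the parameters, $n$, $M$ and $q$.*

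No closeness near the front is assumed, since $h$ is large.

*Proof.* **Step 1: an auxiliary density.** Let $\hat S$ solve

$$
\hat S_t=D\Delta\hat S+c\hat S_z-\alpha I\mathbf 1_Q\hat S,\qquad\hat S(-L^2)=U .
$$

By (M2), $I\mathbf 1_Q\le Che^{-3\lambda z/4}$. Since $D\lambda<c$, comparison gives

$$
e^{-CL^2}\le\hat S\le\sigma,\qquad\sigma-\hat S\le Che^{-3\lambda z/4}. \tag{3.3}
$$

Let $Q'=[-L^2,0]\times\{-h-1\le z\le L^3/2,\ |y|\le L^3/2\}$. In $Q$, the function $|S-\hat S|$ is a subsolution of $u_t=D\Delta u+cu_z+ML^{-6}$. By (M1),

$$
|S-\hat S|\le CL^{-4}+C\min\big(1,e^{-\lambda(z-h)-\nu(t+L^2)}\big)\quad\text{in }Q'. \tag{3.4}
$$

Here the sides of $Q$ are handled by the barrier $Ce^{C(t+L^2)-L^3}(\cosh z+e^{\langle y\rangle})$, which is negligible in $Q'$.

**Step 2: the entropy inequality.** Let $\mathcal L=\partial_t-d\Delta-c\partial_z$. If positive functions satisfy $\mathcal Lu=Au$ and $\mathcal Lv=Bv$, then

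$$
\mathcal LH(u|v)=BH(u|v)+(A-B)(u-v)-dv\,|\nabla\log(u/v)|^2 .
$$

Apply this to $(I,V)$, and to $(\hat S,U)$ with $D$ in place of $d$. The two middle terms are $\alpha(S-U)(I-V)$ and $-\alpha(I-V)(\hat S-U)$. They cancel up to $\alpha(S-\hat S)(I-V)$.

Put $E_S=e^{\lambda z}H(\hat S|U)$ and $E_I=e^{\lambda z}H(I|V)=H(w|W)$. Both are nonnegative, and in $Q'$

$$
\begin{aligned}
&\big(\partial_t-D\Delta-(c-2D\lambda)\partial_z+\nu\big)E_S\\
&\quad+\big(\partial_t-d\Delta-b\partial_z+\alpha(\sigma-U)\big)E_I\le\alpha h\,|S-\hat S|.
\end{aligned}\tag{3.5}
$$

**Step 3: rough bounds in $Q'$.** By (3.3), $E_S\le Ch^2e^{-\lambda z/2}$ for $z\ge C\log h$, and $E_S\le CL^2e^{\lambda z}$ everywhere. So $E_S\le L^3$, and $E_S$ is negligible for $|z|\ge h$.

Where $w\ge W/2$ we have $E_I\le|w-W|$. This applies for $z\ge3h$, and for $z\ge h$ if $b>0$. For $z\le3h$, use (2.2) from the point $(t-5h,3h,y)$. It gives $I\ge e^{-Ch}$, hence $E_I\le w+ChW$.

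Therefore $E_I\le Ch^2$ in $Q'$, and $E_I$ is negligible for $z\le-h$. If $b>0$, then $E_I\le L^{-2}$ for $z\ge h$.

**Step 4: the weight.** Fix $t_*\in[-2,0]$. Put $\tau=t_*-t$ and $\bar\tau=\tau+h^2$. Let $\Gamma$ be the heat kernel of $d\Delta_y$, with $\Gamma=1$ if $n=1$. Let $\phi(z)=h\phi_0(z/h)$, where $\phi_0$ is smooth and nondecreasing, $\phi_0=1$ on $(-\infty,-2]$, and $\phi_0(s)=s+2$ for $s\ge0$. Define

$$
\chi=\Gamma(\bar\tau,y)\cdot
\begin{cases}
\phi\,\bar\tau^{-3/2}e^{-\phi^2/4d\bar\tau},&b=0,\\
e^{d\tau/L^2}\operatorname{sech}\big((z-b\tau)/L\big),&b>0.
\end{cases}
$$

For $z\le h$, the second factor has $t$-derivative and first two $z$-derivatives bounded by $C/h$ times itself.

We claim that

$$
\chi_t+d\Delta\chi-b\chi_z-\alpha(\sigma-U)\chi\le0\quad\text{everywhere.} \tag{3.6}
$$

For $b>0$, this follows from $\operatorname{sech}''\le\operatorname{sech}$. For $b=0$ and $z\ge0$, $\chi$ solves the backward heat equation. For $b=0$ and $z\le0$, the damping $\alpha(\sigma-U)\ge a$ dominates $C/h$.

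In the same way, $\nu>0$ gives

$$
\chi_t+D\Delta\chi-(c-2D\lambda)\chi_z-\nu\chi\le0\quad\text{for }z\le h,\ |y|^2\le h\bar\tau. \tag{3.7}
$$

Elsewhere in $Q'$, the left side of (3.7) multiplied by $E_S$ is negligible. Indeed $E_S$ is negligible for $z\ge h$, while $\Gamma$ and its derivatives are negligible for $|y|^2\ge h\bar\tau$.

Multiply (3.5) by $\chi$, cut off on a unit scale outside $\{-h\le z\le L^{5/2},\ |y|\le L^{5/2}\}$, and integrate over $-L^2\le t\le t_*$. The cutoff errors are negligible, by Step 3 on the left side and by the decay of $\chi$ on the other sides. Two terms remain.

*The initial term.* At $t=-L^2$ we have $E_S=0$. If $b=0$, then $\int\chi\le C/L$ over the region of integration. If $b>0$, then $\int\chi\le CL$, and $\chi$ is negligible for $z\le h$. In both cases Step 3 gives $\int\chi E_I\le Ch^2/L$.

*The source term.* The first part of (3.4) contributes at most $Ch\cdot L^{-4}\cdot L^2\cdot L$. The second part is negligible unless $z\le2h$ and $t+L^2\le Ch$. On that set $\int\chi\,dy\le Ch/L^3$, so it contributes at most $Ch^4/L^3$.

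Now $\chi(t_*)\ge ah^{-n-1}$ for $|z|,|y|\le h$, and $H(u|v)\ge(u-v)^2/(2\max(u,v))$. We obtain

$$
\int_{|z|,|y|\le h}e^{\lambda z}\big[(\hat S-U)^2+(I-V)^2\big](t_*)\le Ch^{n+3}/L. \tag{3.8}
$$

**Step 5: pointwise bounds.** Interior estimates give $|\nabla I|\le C\min(1,he^{-3\lambda z/4})$ in $Q'$. They also give $|\nabla\hat S(t_*)|\le C$ if $D>0$. If $D=0$, then

$$
\log\hat S(t,z,y)=\log U(z+c(t+L^2))-\alpha\int_{-L^2}^tI(s,z+c(t-s),y)\,ds,
$$

so $|\nabla\hat S|\le Ch$ on the domain of (3.8).

For $z\ge-\frac{\log L}{2\lambda}$ we have $e^{\lambda z}\ge L^{-1/2}$. Interpolating (3.8) with the gradient bounds gives $|\hat S-U|+|I-V|\le L^{-\theta}$ for such $z$ up to $h-1$. For larger $z$, the quantities $I$, $V$, $\sigma-U$ and $\sigma-\hat S$ are negligible. We conclude by (3.4) and (M1). ∎

**Corollary 3.2.** *The wave with given $\sigma$ and $c$ is unique up to translation.*

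*Proof.* A second wave normalised by (2.5) satisfies (M1) and (M2) for all large $L$. ∎

## 4. The first front and its wake

In this section $N$ and $n$ are arbitrary, and a single strain $k_1$ attains $c_1$. We drop its index. Thus $\sigma=S_0$, $c=c_1$ and $b=0$.

For a unit vector $e$, let $z=x\cdot e-ct$, and let $y$ be the component of $x$ orthogonal to $e$. All constants are uniform in $e$. Since $r_{k,0}\le c^2/4d_k$, we have $I_k\le\min(M,Ce^{-cz/2d_k})$. Comparison in the equation for $S$ then gives

$$
S_0-S+\sum_kI_k\le Ce^{-az}. \tag{4.1}
$$

**Proposition 4.1.** *There is a continuous function $\xi$ such that, with $X=ct-\frac{n+2}{2\lambda}\log t+\xi(e)$,*

$$
|S(t,se)-U(s-X)|+|I(t,se)-V(s-X)|\le t^{-\theta}
$$

*for large $t$ and all $s\ge X-\theta\log t$.*

*Proof.* The function $w$ solves $w_t=d\Delta w-gw$, where $0\le g=\alpha(S_0-S)\le Ce^{-az}$. Also $w\le Me^{\lambda z}$, and $w(0)$ has compact support.

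Given $t$, put $\ell=K\log(2+t)$ with $K$ large. On $z>-\ell$, compare $w$ with $Me^{-\lambda\ell}$ plus the Dirichlet heat flow of $w(0)$. Combining this with the bound $w\le Ce^{-a|y|^2/(1+t)}$ gives, everywhere,

$$
w\le C(1+z_+)(1+t)^{-\frac{n+2}2}\log^2(2+t)\,e^{-a|y|^2/(1+t)}. \tag{4.2}
$$

We have

$$
\frac d{dt}\int z_+w=d\int w(t,0,y)\,dy-\int z_+gw=O(t^{-3/2}\log^2t).
$$

So $\int z_+w$ converges to a limit $A(e)$. The convergence is uniform in $e$, so $A$ is continuous.

To see that $A>0$, let $d\psi''=Ce^{-az}\psi$ with $\psi(0)=0$ and $\psi'(0)=1$, where $C,a$ are the constants bounding $g$. Then $z\le\psi\le C'z$ for $z\ge0$, and $\int_{z>0}\psi w$ is nondecreasing in time.

Now write Duhamel's formula for $w(t)$ on $z>0$, with kernel $G\Gamma$, boundary values $w(s,0,\cdot)$ and source $-gw$. By (4.2) and $d\int G\,d\tau\le z'$, the times $s\ge t/2$ contribute $O(t^{-(n+2)/2}\log^2t)$. For $s\le t/2$ there is a constant $\kappa_0>0$ such that

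$$
G(t-s,z,z')\,\Gamma(t-s,y-y')=\kappa_0\,zz'\,t^{-\frac{n+2}2}\Big(1+O\Big(\frac{s+z^2+z'^2+|y|^2+|y'|^2}t\Big)\Big).
$$

Dividing by $z'$ and letting $z'\to0$ gives the corresponding expansion of the boundary kernel. By (4.2), the initial datum and the times $s\le t/2$ therefore contribute

$$
\kappa_0\,z\,t^{-\frac{n+2}2}\Big(A+O\big(t^{-1/2}\log^2t+(z^2+|y|^2)/t\big)\Big).
$$

Using (4.2) again for $z\le0$, we find

$$
w=\kappa_0A\,t^{-\frac{n+2}2}\big(z_++O(\log^2t)\big)\qquad\text{for }z\le t^{1/3},\ |y|\le t^{1/3}. \tag{4.3}
$$

Given a large time $t_*$, move the origin to $(t_*,Y)$, where $e^{\lambda Y}=\kappa_0At_*^{-(n+2)/2}$. Take $L=t_*^{1/10}$ and $q=3$. Then (4.3) and (2.5) give (M2). Condition (M1) follows from (4.1), and from (2.1) for the other strains. Proposition 3.1 proves the claim for $s-X\le L^3$, with $\xi=\lambda^{-1}\log(\kappa_0A)$. Beyond that range, use (4.1). ∎

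To describe the region behind a front, we use the function

$$
B(t,\cdot)=e^{tD\Delta}\langle x\rangle^{-\gamma},\qquad 0<\gamma<1 .
$$

It is comparable to $(1+|x|+\sqrt{Dt})^{-\gamma}$.

**Lemma 4.2.** *Let $\Omega=\{t\ge t_0,\ |x|\le y(t)\}$ or, if $n=1$, $\Omega=\{t\ge t_0,\ -y^-(t)\le x\le y^+(t)\}$. Suppose that $y$, or each $y^\pm$, is Lipschitz with derivative tending to a positive limit. Suppose also that $|S-S_*|+\sum I_k\le Ct^{-\gamma}$ on the lateral boundary, for a constant $S_*>0$. Then:*

1. *$S\le S_*+CB$ in $\Omega$.*
2. *If $\alpha_kS_*<\mu_k$ for all $k$, then $|S-S_*|+\sum I_k\le CB$ in $\Omega$, and $\int\mathbf 1_\Omega I_k\,dt\to0$ as $|x|\to\infty$.*

*Proof.* We may increase $t_0$. Note that $B\ge at^{-\gamma}$ in $\Omega$. Part 1 follows by comparison, since $S_t\le D\Delta S$.

For part 2, let $\psi=e^{a(\langle x\rangle-y(t))}$ or $\psi=e^{a(x-y^+)}+e^{-a(x+y^-)}$, with $a$ small.

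If $D>0$, part 1 makes every $\alpha_kS-\mu_k$ uniformly negative in $\Omega$ for large $t$. Hence $I_k\le Ct^{-\gamma}\psi$. Since $(\partial_t-D\Delta)(-t^{-\gamma}\psi)\ge t^{-\gamma}\psi/C$, comparison gives $S_*-S\le C_1B-C_2t^{-\gamma}\psi$ for $C_1\gg C_2\gg1$. Both claims follow.

If $D=0$, then $\alpha_kS-\mu_k\le-\eta<0$ in $\Omega\cap\{|x|\ge x_0\}$, for some $\eta$ and $x_0$. So $I_k\le Ct^{-\gamma}\psi+J$, where

$$
J_t=d_k\Delta J-\eta J+CI_k\mathbf 1_{|x|\le x_0},\qquad J(t_0)=0.
$$

By Lemma 2.1 the source is bounded and integrable. Hence $J$ and $\int J\,dt$ are $O(e^{-a|x|})$ for large $|x|$. It follows that $I_k\le CB$, and that $\int\mathbf 1_\Omega I_k\,dt\le C|x|^{-\gamma}$ for large $|x|$. Integrating $\partial_t\log S=-\sum\alpha_kI_k$ from the boundary gives $S\ge S_*-CB$. ∎

*Proof of Theorem A.* Put $y(t)=ct-\big(\frac{n+2}{2\lambda}+\frac\theta2\big)\log t$. For $|x|\ge y(t)$, use Proposition 4.1 and (4.1). For $|x|\le y(t)$, use Lemma 4.2 with $S_*=\sigma_-$. Its hypotheses hold by Proposition 4.1 and Lemma 2.2. ∎

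## 5. A rough estimate forces the wave profile

We return to (3.1), now with $n=1$.

**Proposition 5.1.** *Fix $\gamma\in(0,\frac12)$. Let $T$ be large, and put $\varepsilon=T^{-\gamma}$ and $Z=T\log T$. Let $(S,I)$ solve (3.1) for $-T-1\le t\le0$. Suppose that in $\mathcal B=[-T,0]\times[-Z,Z]$:*

- **(F1)** *$f\le T^{-2}$ and $S\le\sigma+\varepsilon$.*
- **(F2)** *$S\ge\sigma-\varepsilon$ and $|\log w|\le\varepsilon T$ for $z\ge\varepsilon T$.*

*Then there is $Y$ with $|Y|\le T^{1-\theta}$ such that, for $-2\le t\le0$,*

$$
|S-U(z-Y)|+|I-V(z-Y)|\le T^{-\theta}\qquad\text{for }Y-\theta\log T\le z\le Z,
$$

*and $I\le T^{-2}$ for $Y+(\log T)^C\le z\le Z$. The constants depend only on the parameters, $M$ and $\gamma$.*

We use the scales

$$
\delta=\sqrt\varepsilon\log T,\quad\beta=\varepsilon^{1/3},\quad\Lambda=1/\beta,\quad\ell=\log^2T,\quad L=\varepsilon^{-1/20}.
$$

Note that $\delta\ll\beta$, $\varepsilon\ll\beta^2$ and $L^3\ll\Lambda^{2/3}$.

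### 5.1 Tools

**Lemma 5.2.** *Let $u>0$ be a bounded solution of $u_t=du_{zz}+b'u_z+vu$ on $[-T,0]\times\mathbb R$, where $b'$ is a bounded constant. Suppose $|v|\le C\varepsilon$ and $|\log u(-T)|\le C\varepsilon T$. Then, for $t,t'\in[-T/2,0]$,*

$$
|u_z/u|\le C\delta,\qquad|\log u(t,z)-\log u(t',z)|\le C\delta(1+|t-t'|).
$$

*Proof.* By a change of frame we may take $b'=0$. Comparison gives $|\log u|\le C\varepsilon T$ and

$$
u(t)=e^{O(\varepsilon\tau)}\,e^{d\tau\partial_z^2}u(t-\tau). \tag{5.1}
$$

For any positive $u_0$, the function $\log(e^{d\tau\partial_z^2}u_0)+z^2/4d\tau$ is convex, by Hölder's inequality. Let $g=\log u(t,\cdot)$ with $t\ge-3T/4$. For $0<|s|\le\sqrt\varepsilon T/4$, the choice $\tau=|s|/\sqrt\varepsilon$ gives

$$
g(z+2s)-2g(z+s)+g(z)\ge-C\sqrt\varepsilon\,|s|.
$$

So the quotient $Q(s)=(g(z+s)-g(z))/|s|$ satisfies $Q(s)\le Q(2s)+C\sqrt\varepsilon$. When $|s|$ is of order $\sqrt\varepsilon T$, we have $|Q(s)|\le C\sqrt\varepsilon$. After $O(\log T)$ doublings we get $Q(s)\le C\delta$ for $1\le|s|\le2$.

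This holds for all $z$ and both signs of $s$. Hence $|g(z+s)-g(z)|\le C\delta(1+|s|)$ for all $s$. Inserting this in (5.1) with $\tau\le1$ gives the time estimate.

Finally, in the backward unit cylinder at $(t,z)$, the function $u/u(t,z)-1$ is $O(\delta)$ and solves the heat equation with source $O(\varepsilon)$. The interior gradient estimate finishes the proof. ∎

The next observation is used several times.

**(★)** *Let $\zeta$ be affine on $[t_0,t_1]\subset[-T,0]$, with slope $O(\beta)$ and $|\zeta|\le T$. Suppose that, in $\mathcal B$, $I\le T^{-2}$ for $z\ge\zeta(t)$. Suppose also that $S(t_0,z)\ge\sigma-\varepsilon'$ for $z\ge\zeta(t_0)$, where $\varepsilon'\ge\varepsilon$. Then $S\ge\sigma-\varepsilon'-\varepsilon$ for $z\ge\zeta(t)+\ell$.*

Indeed, since $\nu>0$, comparison gives $\sigma-S\le\varepsilon'+CT^{-2}(t-t_0)+\sigma e^{-\lambda(z-\zeta(t))}$.

Define $v=\alpha\max(S-\sigma,-3\varepsilon)$ in $\mathcal B$, and $v=0$ outside. Let $\Phi$ solve

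$$
\Phi_t=d\Phi_{zz}+b\Phi_z+v\Phi. \tag{5.2}
$$

We take $\Phi(-T)=w(-T)$ on $[\varepsilon T,Z]$ and $\Phi(-T)=e^{C\varepsilon T}$ elsewhere, with $C$ so large that $w\le e^{C\varepsilon T}$ in $\mathcal B$. Lemma 5.2 applies to $\Phi$. In $\mathcal B$, $w$ is a subsolution of (5.2), and a solution wherever $S\ge\sigma-3\varepsilon$.

In comparisons involving $w$, the sides $z=\pm Z$ are handled by the barrier $e^{C(t+T)+T-Z}\cosh z$. It is at most $e^{-T}$ for $|z|\le Z/2$, and we do not mention it again. In particular, $w\le2\Phi$ for $|z|\le Z/2$. The translations made below are $o(T)$, so their effect on the box is harmless.

### 5.2 Proof of Proposition 5.1 when $b>0$

Choose $Y=O(\varepsilon T)$ with $\Phi(0,Y)=e^{\lambda Y}$. Move the origin to $Y$, rescaling $\Phi$ in the same way as $w$. By Lemma 5.2, and by $|\log\Phi|\le C\varepsilon T$ for $t\le-T/2$,

$$
|\log\Phi|\le C\delta(1+|t|+|z|).
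$$

Hence $I\le T^{-2}$ for $z\ge\ell+\beta|t|$. By (★), $S\ge\sigma-2\varepsilon$ for $z\ge2\ell+\beta|t|$.

In the latter region $\Phi-w$ solves (5.2) with zero initial data. On its left boundary, $|\Phi-w|\le2e^{C\delta|t|}$. Therefore

$$
|\Phi-w|\le2\exp\Big(-\frac b{2d}\big(z-2\ell-2\beta|t|\big)\Big)+e^{-T/2}\qquad(z\le Z/3).
$$

The exponential is a supersolution because $b^2/4d\gg\beta$.

For $|t|\le2L^2$ and $|z|\le L^3$ we thus have $w\le3$, and $|w-1|\le C\delta L^3\ll L^{-2}$ if $z\ge3\ell$. So (M1) and (M2) hold with $q=3$. Proposition 3.1 gives the conclusion for $z\le L^3$. The bounds on $I$ and $S$ above give it for larger $z$. ∎

### 5.3 Proof of Proposition 5.1 when $b=0$

Now the front absorbs its own leading edge, and $w$ is not close to $\Phi$ near it.

**Step 1: locating the front.** Put $\kappa=d\beta/2$ and

$$
g(t)=\max\Big(-\frac{\kappa T}4,\ \max\big\{z+\kappa s:\ (s,z)\in\mathcal B,\ s\le t,\ I(s,z)\ge T^{-2}\big\}\Big).
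$$

This function is nondecreasing, and $g\le C\varepsilon T$ by (F2). By (★),

$$
S(s,z)\ge\sigma-2\varepsilon\qquad\text{for }s\le t,\ z\ge g(t)-\kappa s+\ell. \tag{5.3}
$$

We claim that $g$ is not constant on $[-2\Lambda^2,-\Lambda^2]$. Suppose it equals $g_0$ there. Then the line $z=g_0-\kappa t$ contains a point, at a time $-\Lambda^2-\tau$, of one of two kinds:

- If $g_0>-\kappa T/4$, a point with $\tau\ge\Lambda^2$ and $I\ge T^{-2}$.
- If $g_0=-\kappa T/4$, the point with $z=\varepsilon T$. There $\tau\ge T/5$ and $I\ge e^{-C\varepsilon T}$.

In both cases $\log I\ge-o(\kappa\tau)$ at this point. Use (2.2) to move a distance $\ell+\tau^{1/3}$ to the right of the line. Then use (2.3) parallel to the line, up to time $-\Lambda^2$.

In the original frame this tube has velocity $c-\kappa$. By (5.3), the growth rate along it is at least

$$
r-2\alpha\varepsilon-(c-\kappa)^2/4d\ge\lambda\kappa/2.
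$$

The losses are $O(\ell+\tau^{1/3})=o(\kappa\tau)$. So $I\ge1$ at a point to the right of the line, which contradicts the definition of $g$.

Hence there are $s\in[-2\Lambda^2,-\Lambda^2]$ and $z_0=O(\beta T)$ with

$$
I(s,z_0)\ge T^{-2},\qquad g(s)=z_0+\kappa s.
$$

**Step 2: the solution is steep ahead of $z_0$.** Let $\Psi$ solve (5.2) with $\Psi(-T)=e^{\beta z}$. Then $\log\Psi=\beta z+O(\beta^2T)$. Lemma 5.2, applied to $e^{-\beta z-d\beta^2(t+T)}\Psi$, gives $\Psi_z/\Psi=\beta+O(\delta)$ for $t\ge-T/2$.

On $z\ge\varepsilon T$, the function $\Phi-w$ solves (5.2) with zero initial data. Hence, for $z\le Z/2$,

$$
|\Phi-w|\le\exp\Big(C\varepsilon T-\frac{\beta z}8+\frac{d\beta^2}{64}(t+T)\Big)+e^{-T}.
$$

At $t=-T/2$ and $z\ge\kappa T/4$, the exponent is at most $C\varepsilon T-d\beta^2T/128$. So $1/2\le w/\Phi\le2$ there. Also $\Phi/\Psi$ is decreasing in $z$ at that time. The ratio $u=w/\Psi$ therefore satisfies

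$$
u(-T/2,z_2)\le4u(-T/2,z_1)\qquad\text{for }\kappa T/4\le z_1\le z_2\le Z/2. \tag{5.4}
$$

For $-T/2\le t\le s$, let $\zeta(t)=g(s)-\kappa t+\ell$. By (5.3), for $z\ge\zeta(t)$ we have

$$
u_t=\mathcal Au,\qquad\mathcal A=d\partial_z^2+2d(\Psi_z/\Psi)\partial_z.
$$

The function $\vartheta=1-e^{-\beta(z-\zeta(t))}$ is a subsolution, because

$$
\vartheta_t-\mathcal A\vartheta=\beta(1-\vartheta)\big(\kappa-d\beta+O(\delta)\big)\le0 .
$$

Consider the function of two space variables

$$
\vartheta(t,z_1)\,u(t,z_2)-4u(t,z_1),\qquad\zeta(t)\le z_1\le z_2\le Z/2 .
$$

It is a subsolution for $\partial_t-\mathcal A_{z_1}-\mathcal A_{z_2}$. It is nonpositive at $t=-T/2$, by (5.4), and on the faces $z_1=\zeta$ and $z_1=z_2$. On the face $z_2=Z/2$ it is at most $e^{-\beta Z/3}$. By the maximum principle it is at most $e^{-\beta Z/3}$ everywhere.

Take $t=s$ and $z_1=z_0+\ell+1$. There $\vartheta\ge\beta/2$ and $w\le Me^{\lambda z_1}$. Also $\Psi(s,z_2)\le\Psi(s,z_1)e^{2\beta(z_2-z_1)}$ and $e^{-\beta Z/3}\Psi(s,z_1)\le e^{\lambda z_0}$. We obtain

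$$
w(s,z)\le e^{\lambda z_0+C\ell+2\beta(z-z_0)}\qquad\text{for }z_1\le z\le Z/2.
$$

For $z\le z_1$, the same bound follows from $I\le M$. It persists up to $t=0$ by comparison, because $\beta^2|s|\le2$.

Move the origin to $z_0$. For $s\le t\le0$ and $|z|\le Z/3$, we now have

$$
w\le e^{C\ell+2\beta z},\qquad w(s,0)\ge T^{-2},\qquad I\le T^{-2}\ \text{ and }\ S\ge\sigma-3\varepsilon\ \text{ for }z\ge C\ell. \tag{5.5}
$$

The bound on $S$ follows from (5.3) and (★).

**Step 3: the leading edge is linear.** Put $\rho=\log^3T$. We write $\lesssim$ for inequalities that hold up to a power of $\log T$.

Since $\varepsilon\Lambda^2=\beta$, comparison using (5.5) gives, for $-\Lambda^2/2\le t'<t\le0$ and $z\le\Lambda$,

$$
w(t,z)\le(1+C\beta)\int_{-\rho}^{\rho\Lambda}G(t-t',z+\rho,z'+\rho)\,w(t',z')\,dz'+e^{-a\rho}\quad(z\ge-\rho), \tag{5.6}
$$

$$
w(t,z)\ge(1-C\beta)\int_{\rho}^{\rho\Lambda}G(t-t',z-\rho,z'-\rho)\,w(t',z')\,dz'-e^{-a\rho}\quad(z\ge\rho). \tag{5.7}
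$$

The error in (5.6) has two sources. The boundary values at $-\rho$ are at most $Me^{-\lambda\rho}$. The data beyond $\rho\Lambda$ are at most $e^{C\ell-\rho+3\beta z}$.

For $-\Lambda^2/2\le t\le-\Lambda^2/4$, define

$$
A(t)=\int_{-\rho}^{\rho\Lambda}P(-t,z+\rho)\,w(t,z)\,dz .
$$

Then $e^{-C\ell}\le A(t)\le e^{C\ell}$. The upper bound follows from (5.5). For the lower bound, use (2.2) to pass from $(s,0)$ to a unit interval inside the half-line $z\ge C\ell$ of (5.5). The Dirichlet kernel of that half-line then gives $w\ge e^{-C\ell}$ on $[\Lambda,2\Lambda]$.

Divide $[-\Lambda^2/2,-\Lambda^2/4]$ into $\lceil\rho\rceil$ equal intervals. Since $\rho\gg\ell$, one of them, $[t_1,t_2]$, satisfies $A(t_1)\le2A(t_2)$. Put $A=A(t_2)$. Note that $e^{-a\rho}/A$ is negligible.

By (2.4), if $z\le2\Lambda^{2/3}$, $z'\le2\rho\Lambda$ and $\tau\ge\Lambda^2/8\rho$, then

$$
\Big|\frac{G(\tau,z,z')}{zP(\tau,z')}-1\Big|\lesssim\Lambda^{-2/3}. \tag{5.8}
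$$

Also $P(t_2-t_1,\cdot)\lesssim P(-t_1,\cdot)$, since $\tau^{3/2}P$ increases with $\tau$. So (5.6), applied from $t_1$ to $t_2$, gives $w(t_2,z)\lesssim(1+z_+)A$ for $-\rho\le z\le\Lambda^{2/3}$. This range of $z$ therefore contributes $\lesssim A/\Lambda$ to the integral defining $A(t_2)$. On the remaining range,

$$
P(\tau,z-\rho)\ge(1-2\rho\Lambda^{-2/3})P(\tau,z+\rho).
$$

Now apply (5.6)–(5.8) from $t'=t_2$ to any $t\in[-\Lambda,0]$. On the range of integration, $|P(t-t_2,\cdot)/P(-t_2,\cdot)-1|\lesssim1/\Lambda$. The two integrals are thus $(z+\rho)A$ and at least $(z-\rho)A$, up to relative errors $\lesssim\Lambda^{-2/3}$. Together with $w\le Me^{\lambda z}$, this gives

$$
|w(t,z)/A-z_+|\lesssim1\qquad\text{for }-\Lambda\le t\le0,\ z\le\Lambda^{2/3}.
$$

Move the origin by $\lambda^{-1}\log A=O(\ell)$, which divides $w$ by $A$. By (2.5) and (5.5), conditions (M1) and (M2) hold for a large fixed $q$. Proposition 3.1 gives the conclusion for $z\le L^3$. For larger $z$ it follows from (5.5) and (F2). ∎

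## 6. Proof of Theorem B

We treat both half-lines simultaneously and write the argument for $x>0$. We prove the following statement for $j=1,\dots,m$.

**(P$_j$)** *There are $\gamma,a,\eta>0$ and a Lipschitz function $X_j$ with $\dot X_j=c_j+O(t^{-\gamma})$ such that, for large $t$ and with $y_j=X_j-a\log t$:*

1. *Estimate (1.4), with $j$ in place of $m$, holds for $x\ge y_j(t)$.*
2. *For $k\neq k_j$, $I_k$ is negligible for $|x-c_jt|\le\eta t$.*
3. *If $k$ is active at stage $j$, then $\log I_k(t,c_jt)=-t\,\omega_{k,j}(c_j)+O(t^{1-\gamma})$.*

Let $0\le j<m$, and assume (P$_j$) if $j\ge1$. Write $c=c_{j+1}$ and $\omega_k=\omega_{k,j}$. Steps 1 and 2 are written for $j\ge1$. For $j=0$, the bounds they provide follow from (2.1) and (4.1).

**Step 1: upper bounds.** On the curve $x=y_j(t)$ we have $|S-S_j|+\sum I_k\le Ct^{-\gamma}$. Lemma 4.2 gives

$$
S\le S_j+C(1+x)^{-\gamma}\qquad(0\le x\le y_j). \tag{6.1}
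$$

Let $k$ be inactive. Then $\alpha_kS-\mu_k\le r_{k,j}/2<0$ for $x_0\le x\le y_j$, with $x_0$ large. By comparison,

$$
I_k\le Ce^{-ax}+Ct^{-K}e^{-a(y_j-x)}. \tag{6.2}
$$

Here $K=\gamma$ for $k=k_j$, and $K$ is arbitrary for the other inactive strains.

Let $k$ be active, and let $0\le p\le p_{k,j}$. By (6.1), the function

$$
C\exp\big(-px+(d_kp^2+r_{k,j})t+Ct^{1-\gamma/2}\big)
$$

is a supersolution for $I_k$ on $\sqrt t\le x\le y_j$. It exceeds $M$ at $x=\sqrt t$. It exceeds $I_k$ at $x=y_j$, by part 3 of (P$_j$) and (2.2). Optimising over $p$ and decreasing $\gamma$, we get

$$
\log I_k\le-t\,\omega_k(x/t)+Ct^{1-\gamma}\qquad(\sqrt t\le x\le y_j). \tag{6.3}
$$

**Step 2: the plateau.** For active $k$ we have $\omega_k(s)\ge a(s-c)$ for $s\ge c$. So all active strains are negligible for $\zeta(t)\le x\le y_j$, where $\zeta=ct+t^{1-\gamma/2}$. In this region (6.2) gives

$$
(\partial_t-D\partial_x^2)(S_j-S)\le Ct^{-\gamma}e^{-a(y_j-x)}+Ct^{-3}.
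$$

Take $a$ with $Da\le c$, and $C_1\gg C_2\gg1$. Comparison yields

$$
S_j-S\le C_1B-C_2t^{-\gamma}e^{-a(y_j-x)}-C_2t^{-2}+S_je^{-a(x-\zeta(t))}.
$$

After decreasing $\gamma$, which we may take at most $1/4$,

$$
|S-S_j|+\sum_kI_k\le Ct^{-\gamma}\qquad(ct+t^{1-\gamma}\le x\le y_j). \tag{6.4}
$$

**Step 3: lower bounds.** Fix a small $\eta>0$, with $c+\eta<c_j$ if $j\ge1$. Let $k$ be active, let $c+t^{-\gamma/2}\le s\le c+\eta$, and put $p=\omega_k'(s)$. Follow the line of velocity $2d_kp$ backwards from $(t,st)$.

If $2d_kp=s$, which is always so when $j=0$, the line reaches the origin, and we put $t'=0$. Otherwise it meets the ray $x=c_j\tau$ at a time $t'\le(1-a)t$. Along the line, for $t'<\tau\le t$,

$$
-\tau\,\omega_k(x/\tau)=-px+(d_kp^2+r_{k,j})\tau .
$$

This quantity changes at the rate $r_{k,j}-d_kp^2$. That is exactly the rate in (2.3) for velocity $2d_kp$ and potential $r_{k,j}$.

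Let $t''=t'+Ct^{1-\gamma}$. Apply (2.2) from $(t',c_jt')$, using part 3 of (P$_j$), or from $(1,0)$ if $t'\le t^{1-\gamma}$. This gives $\log I_k\ge-t''\omega_k(x/t'')-Ct^{1-\gamma}$ at the point of the line at time $t''$.

For $t''\le\tau\le t$, the line stays in the region (6.4), at distance at least $t^{1/3}$ from its boundary. On the left this follows from $x/\tau\ge c+t^{-\gamma/2}$. On the right it follows from $2d_kp_{k,j}<c_j$.

So (2.3) gives $\log I_k(t,st)\ge-t\omega_k(s)-Ct^{1-\gamma/2}$. By (2.2), this extends to all $s\in[c,c+\eta]$. Together with (6.3), and after decreasing $\gamma$,

$$
\log I_k=-t\,\omega_k(x/t)+O(t^{1-\gamma})\qquad(c\le x/t\le c+\eta). \tag{6.5}
$$

By (2.7), this proves part 3 of (P$_{j+1}$). Part 2 follows from (6.2) and (6.3), because $\omega_k(c)>0$ for every active $k\ne k_{j+1}$.

**Step 4: the next front.** For $j=0$, Proposition 4.1, (2.1) and (4.1) complete (P$_1$).

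Let $j\ge1$ and $k=k_{j+1}$. Then $\omega_k(c)=0$, and $\omega_k'(c)$ is the decay rate $\lambda$ of the wave $V_{j+1}$. With $z=x-ct$, estimate (6.5) becomes

$$
\log I_k=-\lambda z+O(t^{1-\gamma}+z^2/t)\qquad(0\le z\le\eta t).
$$

Let $t_*$ be a large integer, and put $T=t_*^{1-\gamma/2}$. For $t_*-T\le t\le t_*$ and $0\le z\le T\log T$, this error is at most $T^{1-\gamma/4}$. Together with (6.1), (6.4) and part 2 of (P$_{j+1}$), this verifies (F1) and (F2), with $\sigma=S_j$ and exponent $\gamma/4$.

Proposition 5.1 gives a shift $Y(t_*)$ that is valid on $[t_*-2,t_*]$. Consecutive windows overlap and $U_{j+1}'>0$, so $|Y(t_*+1)-Y(t_*)|\le Ct_*^{-\theta}$. Interpolate $Y$ linearly and set $X_{j+1}=ct+Y(t)$.

Part 1 of (P$_{j+1}$) now follows region by region:

- For $y_{j+1}\le x\le ct+T\log T$, use Proposition 5.1.
- From there to $y_j$, use (6.4).
- Beyond $y_j$, use (P$_j$).

In each region the remaining profiles differ from their limits by a negative power of $t$, by Lemma 2.2. For $x\ge(c_1+1)t$, all the errors are exponentially small in $x$, by (4.1). This completes the induction.

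**Step 5: conclusion.** No strain is active at stage $m$. So part 2 of Lemma 4.2 applies between $-y_m^-$ and $y_m^+$. With (P$_m$), this proves (1.4).

It remains to compute $R_k(\infty,x)$ for large $x$. The times $t\le x/(c_1+1)$ contribute $o(1)$, by (4.1). The times with $y_m(t)\ge x$ contribute $o(1)$, by Lemma 4.2.

The remaining times are comparable to $x$. At such times $I_k=O(t^{-3/2})$, unless $k=k_j$ for some $j$ and $|x-X_j(t)|\le(\log t)^C$. This follows from (2.1), (4.1), (6.2), (6.3), part 2 of (P$_j$), and the last assertion of Proposition 5.1.

In the exceptional window, (1.4) and (2.6) give

$$
\mu_k\int I_k\,dt=\frac{\mu_k}{c_j}\int V_j+o(1)=S_{j-1}-S_j+o(1).
$$

This proves Theorem B. ∎
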